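\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\T{\mathbb{T}}
\newcommand\eps{\varepsilon}
\newcommand\QQ{\mathcal{Q}}
\newcommand\LL{\mathcal{L}}
\newcommand\LU{\operatorname{LU}}
\newcommand\tr{\operatorname{tr}}

\begin{document}
\title{Local Fourier uniformity of the Liouville function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the logarithmically averaged \emph{local Fourier uniformity conjecture}: if $H\to\infty$ with $X$, however slowly, and $H\leq X$, then
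\[ \int_1^X \sup_{\alpha}\Big|\sum_{x<n\leq x+H}\lambda(n)e(-\alpha n)\Big|\,\frac{dx}{x}=o(H\log X). \]
Equivalently, the Liouville function $\lambda$ has small Gowers $U^2$-norm on almost all intervals of any growing length. This is the first open case of the local Gowers uniformity conjecture, which in full is equivalent to the logarithmic Chowla and Sarnak conjectures. The proof shows that local Fourier bias of a multiplicative function propagates, almost without loss, from any length to a power of $X$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is to prove the first open case of a conjecture of Tao on the Gowers norms of the Liouville function $\lambda$ in very short intervals. The inverse theorem of Green, Tao and Ziegler \cite{gtz} says that a bounded function on $[N]=\{1,\dots,N\}$ can have large $U^{s+1}[N]$-norm only by correlating with an $s$-step nilsequence. It was proved for its arithmetic consequences. Together with \cite{gt-mobius} it shows that $\lambda$ is Gowers uniform on $[N]$, and it leads to asymptotics for linear patterns of finite complexity in the primes. The inverse theory has since been sharpened and extended a great deal, see for instance \cite{cgs,gp,lss,mil}.

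Uniformity on $[N]$ says nothing about patterns of infinite complexity such as $n+1,\dots,n+k$. Tao \cite{tao-equiv} discovered that, for $\lambda$, these are governed by uniformity on intervals whose length need not grow with $N$. With the norms $U^{s+1}[H]$ normalised as in \cite{gtz}, the conjecture is as follows.

\begin{conjecture}[$\LU(s)$]
Let $s\geq0$. Then
\[ \lim_{H\to\infty}\limsup_{X\to\infty}\frac1{\log X}\sum_{x\leq X}\frac{\|\lambda(x+\cdot)\|_{U^{s+1}[H]}}{x}=0. \]
\end{conjecture}

He showed, using the inverse theorem, that these statements for all $s$ together are equivalent to the logarithmically averaged conjectures of Chowla and of Sarnak. (He allows more general ranges of summation. We use the range $[1,X]$ throughout.)

For $s=1$ the obstructions to uniformity are the linear phases. Given a function $f$ with $|f|\leq 1$ and an integer $H\geq1$, put
\[ s_H(x):=\sup_{\alpha}\Big|\frac1H\sum_{x<n\leq x+H}f(n)e(-\alpha n)\Big|,\qquad S_f(H;X):=\frac1{\log X}\int_1^X s_H(x)\frac{dx}x. \]
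Since $s_H(x)\ll\|f(x+\cdot)\|_{U^2[H]}\ll s_H(x)^{1/2}$ for integer $x$, the conjecture $\LU(1)$ asserts that $S_\lambda(H;X)$ is small for large $H$. In this form it is called the (logarithmically averaged) local Fourier uniformity conjecture. Its difficulty is that the frequency $\alpha$ may vary arbitrarily with $x$.

Here is what was known, as far as we are aware.
\begin{enumerate}
\item $\LU(0)$ follows from the theorem of Matom\"aki and Radziwi\l\l{} \cite{mr}.
\item Matom\"aki, Radziwi\l\l{} and Tao proved the variant in which the supremum is taken outside the integral \cite{mrt-chowla}. They later proved Fourier uniformity itself for $H\geq X^\theta$, for any fixed $\theta>0$ \cite{mrt}.
\item With Ter\"av\"ainen and Ziegler \cite{mrttz} they extended this to all $s$, and for $s=1$ they reached $H\geq\exp((\log X)^{5/8+\eps})$.
\item For $s=1$ the exponent $5/8$ was lowered to $1/2$ by Walsh \cite{walsh-pyr} and to $2/5$ by Pilatte \cite{pil-fourier}. On the generalised Riemann hypothesis Walsh \cite{walsh-grh} reached $H\geq(\log X)^{\psi(X)}$, for any $\psi(X)\to\infty$.
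\item Kanigowski, Lema\'nczyk, Richter and Ter\"av\"ainen \cite{klrt} treated all $H\to\infty$ when $\alpha$ is confined to a closed set of measure zero.
\end{enumerate}
Thus no result with an unrestricted supremum reached $H=\log X$, even conditionally. We remove the restriction on $H$ altogether.

\begin{theorem}\label{mainthm}
Uniformly for integers $10\leq H\leq X$ we have
\[ S_\lambda(H;X)\ll(\log\log H)^{-1/6}+o_{X\to\infty}(1). \]
In particular $\LU(1)$ is true.
\end{theorem}

The same holds for the M\"obius function, by truncating the identity $\mu(n)=\sum_{d^2|n}\mu(d)\lambda(n/d^2)$ at $d\leq\log H$. We deduce the theorem from the case $H\geq X^\theta$ by means of the following statement, which needs no information about the values of $f$ at primes beyond their size.

\begin{theorem}[Propagation of bias]\label{propagate}
Let $f$ be multiplicative, with $|f|\leq1$ and $|f(p)|=1$ for all primes $p$. Let $A_0$ be a sufficiently large integer and let $\exp(A_0^{30})\leq H\leq X$. Then there is an integer $H'$ with $X^{1/A_0^9}\leq H'\leq X$ such that
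\[ S_f(H;X)\leq S_f(H';X)+O\big((\log A_0)^{-1/6}\big). \]
\end{theorem}

One consequence is a new case of the logarithmic Sarnak conjecture.

\begin{corollary}\label{sarnak}
Let $T$ be a homeomorphism of a compact metric space $Y$, all of whose ergodic invariant probability measures have discrete spectrum. Then $\sum_{n\leq X}\lambda(n)F(T^ny)/n=o(\log X)$ for every continuous $F$ and every $y\in Y$.
\end{corollary}

This was known when there are only countably many ergodic measures \cite{fh}, and when all invariant measures have discrete spectrum \cite{hwy}. The deduction from Fourier uniformity is standard (compare \cite{kklr}), and is recalled in Appendix \ref{app-sarnak}.

We should be clear about the limits of the paper. We do not prove $\LU(s)$ for $s\geq2$, and so we do not obtain new cases of Chowla's conjecture. The logarithmic averaging is also essential to our argument, whereas the results (i)--(iv) hold with the ordinary average over $[X,2X]$.

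\section{Strategy of the proof}\label{strategy}

Suppose that $f$ correlates with $e(\alpha(x)n)$ on many intervals $(x,x+H]$. Multiplying by a prime $p$ gives a correlation on the multiples of $p$ in an interval of length $pH$. We would like to forget the restriction to multiples of $p$. Tao's entropy decrement argument \cite{tao-two} can do this sort of thing when $p$ is smaller than about $\log X$, because it needs the residues of an integer modulo all the primes concerned to be independent. For larger $p$ the danger is that the frequencies $\alpha(n/p)$ conspire with the residues $n\bmod p$. We use multiplicativity at \emph{small} primes to rule out such a conspiracy at \emph{large} ones.

\begin{enumerate}
\item (Second moment) For each dyadic range $p\sim P$ we subtract, from each phase on the multiples of $p$, an extension of it to all integers. It is enough to show that the remainders for different $P$ are almost orthogonal. This is the familiar argument of K\'atai \cite{katai} and Bourgain, Sarnak and Ziegler \cite{bsz}.
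\item (Roots) Extending a phase means choosing a $p$th root of its frequency. In \S\ref{roots-sec} we make the choices so that the remainders are locally Fourier uniform.
\item (Lists) For small primes $q,q'$ one often has $q\alpha(x)\approx q'\alpha(xq'/q)$, as in \cite{mrt}. Following Walsh \cite{walsh-pyr} we glue such relations along paths of length $\ell$. We show in \S\ref{list-sec} that the outcome almost always lies in a short list: $\alpha(x)\approx b\theta$, where $b$ is a product of $\ell$ small primes and $\theta$ has few possible values once $k=bx$ is given.
\item (Decoupling) Now hold $k$ fixed and let $b$ vary. The frequencies vary linearly in $b$, while the residues of $\lfloor k/b\rfloor$ modulo large primes do not correlate with any linear phase. So frequencies and residues decouple.
\item (Expansion) The inner product of two remainders is a bilinear form on a sparse divisibility graph, twisted by the frequencies. Given (iv), it can be bounded by the trace method (\S\ref{expand-sec}, \S\ref{apply-sec}). That method was brought to divisibility graphs by Helfgott and Radziwi\l\l{} \cite{hr}, see also \cite{pil-two}. Our graph has large degree, and the counting is much easier than theirs.
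\item (A common walk) Only an exponentially small proportion of paths is available at a given $x$, and both sides of the bilinear form must use the same $b$. In \S\ref{walk-sec} we run a Metropolis walk in which either side may veto a step. As in communication complexity, the record of vetoes splits the form into $e^{O(\ell')}$ product pieces, where $\ell'$ is the number of steps proposed. The saving in (v) is enough to pay for this.
\item (Iteration) One round raises $\log H$ to a fixed power greater than $1$, at the cost of a negative power of $\log\log H$. These costs are summable.
\end{enumerate}
Linearity of the phases is used most seriously in (iv) and (v), where the phase attached to a closed walk depends only on its steps and not on its starting point.

\section{Basic notation}

We write $\T=\mathbb R/\mathbb Z$, $e(\theta)=e^{2\pi i\theta}$, and $\|\theta\|$ for the distance to the nearest integer. The letters $p,p',q,q'$ denote primes, and $p\sim P$ means $P<p\leq2P$. The symbols $\E,\P$ refer to the uniform distribution unless another is specified. Implied constants are absolute.

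From now on $f$ is as in Theorem \ref{propagate}, and $S(H):=S_f(H;X)$. Apart from the deduction of the two theorems in \S\ref{outline}, $A$ is a sufficiently large integer and
\begin{equation}\label{range}
A^{30}\leq\log H\leq A^{-9}\log X.
\end{equation}
We use the parameters
\begin{gather*}
\eps:=(\log A)^{-1/3},\quad M:=\lfloor\sqrt H\rfloor,\quad X_0:=H^{A^8},\quad m:=A^3,\quad\ell:=A^8,\quad\ell':=A^9,\\
\eta:=(\log H)^{-A^{10}},\qquad\delta:=(\log H)^{-A^{11}},\qquad\delta_0:=(\log H)^{-A^{15}}.
\end{gather*}
A quantity is \emph{moderate} if it is at most $(\log H)^{O(A^{22})}$. By \eqref{range}, moderate quantities are less than $H^{1/A^3}$.

A \emph{scale} is a power of two $P$ with $H^A\leq P\leq H^{A^2}/2$. The large primes are those with $p\sim P$ for some scale $P$. The small primes form the set $\QQ$ of primes in $[Q,(1+\frac1{2\ell'})Q)$, where $Q\in[H^{1/A^2},H^{1/A}]$ will be chosen in Lemma \ref{descent}. By the prime number theorem $|\QQ|\geq Q/\log^3H$, which exceeds every moderate quantity. A product of $j\leq\ell'$ elements of $\QQ$ lies in $[Q^j,2Q^j]$. We put $B:=Q^\ell$, so that $H^{A^6}\leq B\leq H^{A^7}$, and $\E_b$ denotes the average over \emph{all} integers $b\in[B,2B]$.

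We use the inner product
\[ \langle F,G\rangle:=\frac1{\log X}\sum_{X_0<n\leq X}\frac{F(n)\overline{G(n)}}n \]
and the corresponding $L^r$-norms. Put $\Omega_P(n):=1+\E_{p\sim P}\,p1_{p|n}$. Expanding the powers gives
\begin{equation}\label{omega}
\|\Omega_P\|_2^2\ll\log P,\qquad\|\Omega_P\|_4\ll\log P.
\end{equation}

We need the large sieve \cite{mont} in the following form. If $w$ is a measure on $\T$ giving mass at most $\Delta$ to each arc of radius $1/N$, and $J$ is an interval of at most $N$ integers, then
\begin{equation}\label{sieve}
\int\Big|\sum_{n\in J}a_ne(\theta n)\Big|^2dw(\theta)\ll\Delta N\sum_{n\in J}|a_n|^2.
\end{equation}
This follows from the usual form on picking the maximum in each arc.

All the choices made below depend on finitely many values of a step function, so no questions of measurability arise.

\section{A more detailed outline of the argument}\label{outline}

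A single round of the iteration is the following statement.

\begin{proposition}[One round]\label{step}
Under \eqref{range} there is a prime $p\in[H^A,H^{A^2}]$ with $S(H)\leq S(pH)+O((\log A)^{-1/6})$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{propagate}]
Start with $H_0=H$. Write $u_i=\log\log H_i$ and $v_i=\log\log X-u_i$. As long as $H_i<X^{1/A_0^9}$, apply Proposition \ref{step} to $H_i$ with
\[ A_i:=\lfloor\min(e^{u_i/30},e^{v_i/9})\rfloor\geq A_0, \]
and put $H_{i+1}=pH_i\leq X$. Then $u_{i+1}\geq u_i+\log A_i$. If the first term gives the minimum then $u_{i+1}\geq\frac{32}{31}u_i$ and $\log A_i\asymp u_i$. Otherwise $v_{i+1}\leq\frac9{10}v_i$ and $\log A_i\asymp v_i$. As $u_i$ increases and $v_i$ decreases, the process stops, and $\sum_i(\log A_i)^{-1/6}$ is bounded by two geometric series, each $O((\log A_0)^{-1/6})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
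Let $f=\lambda$ and fix $\theta>0$. The main theorem of \cite{mrt} states that $\frac1Y\int_Y^{2Y}s_{H'}(x)\,dx=o(1)$ as $Y\to\infty$, for $Y^\theta\leq H'\leq Y$. Davenport's estimate \cite{dav} gives $s_{H'}(x)\ll1/\log H'$ for $x\leq 2H'$. Hence $S(H')=o(1)$ uniformly for $X^\theta\leq H'\leq X$. Now apply Theorem \ref{propagate}, taking for $A_0$ the smaller of $\lfloor(\log H)^{1/30}\rfloor$ and an integer tending to infinity sufficiently slowly with $X$. (For bounded $H$ there is nothing to prove.)
\end{proof}

We turn to Proposition \ref{step}. For $x\geq0$ choose $\alpha(x)\in\T$ and $c(x)$ of modulus one, depending only on $\lfloor x\rfloor$, with
\[ s_H(x)=\frac1H\sum_{x<n\leq x+H}f(n)\overline{c(x)e(\alpha(x)n)}. \]
Call $x$ \emph{rich} if $s_H(x)\geq\eps$. Suppose that for each large prime we have chosen roots $\alpha_p(x)\in\T$ with $p\alpha_p(x)=\alpha(x)$. For a scale $P$ and a $1$-bounded function $U(p,x)$, define
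\begin{align*}
\Psi_P[U](n)&:=\E_{p\sim P}\,p1_{p|n}\,\frac1H\int_{n/p-H}^{n/p}U(p,x)e(\alpha(x)n/p)\,dx,\\
\Phi_P[U](n)&:=\E_{p\sim P}\,\frac1H\int_{n/p-H}^{n/p}U(p,x)e(\alpha_p(x)n)\,dx,
\end{align*}
and $R_P[U]:=\Psi_P[U]-\Phi_P[U]$. All three are bounded pointwise by $\Omega_P$. The roots are fixed once and for all by the next lemma, which is proved in \S\ref{roots-sec}.

\begin{lemma}[Uniform remainders]\label{base}
The roots can be chosen so that, for all scales $P$, all $1$-bounded $U$, all $\theta$, and all intervals $J$ of at most $MP$ integers exceeding $X_0/2$,
\[ \Big|\sum_{n\in J}R_P[U](n)e(-\theta n)\Big|\ll MP\,\delta_0\log P. \]
\end{lemma}

Put $U_0(p,x):=f(p)c(x)1_{x\text{ rich}}$. The main work of the paper is the following.

\begin{theorem}[Orthogonality]\label{orth}
For scales $P'<P$ we have $\langle R_P[U_0],R_{P'}[U_0]\rangle\ll\eps$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{step}]
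We have $f(pn)\overline{f(p)}=f(n)$ unless $p|n$, and $\log X_0\leq A^{-1}\log X$. Interchanging sum and integral therefore gives
\[ \langle f,\Psi_P[U_0]\rangle=\frac1{\log X}\int_1^Xs_H(x)1_{x\text{ rich}}\frac{dx}x+O(1/A)=S(H)+O(\eps). \]
In $\Phi_P[U_0]$ the pair $(p,x)$ contributes a linear phase on $(px,px+pH]$, so in the same way
\[ |\langle f,\Phi_P[U_0]\rangle|\leq\E_{p\sim P}\,S(pH)+O(1/A). \]
Average over scales with weights proportional to $1/\log P$, noting that $\sum_P1/\log P\asymp\log A$. By \eqref{omega} and Theorem \ref{orth}, the average of the $R_P[U_0]$ has squared $L^2$-norm $O(1/\log A+\eps)$. So its inner product with $f$ is $O(\eps^{1/2})$, and the claim follows.
\end{proof}

\section{Choosing roots}\label{roots-sec}

Fix a scale $P$. In this section $(p,\gamma)$ and $(p,\omega)$ denote random pairs in which $p\sim P$ is uniformly distributed and the second entry lies in $\T$. Define
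\[ \Delta_P(\gamma):=\sup_\theta\P\Big(\Big\|\theta-\gamma-\frac ap\Big\|\leq\frac1{MP}\text{ for some }a\not\equiv0\bmod p\Big). \]
The measure $\E\sum_{a\not\equiv0}\boldsymbol\delta_{\gamma+a/p}$ gives mass at most $\Delta_P(\gamma)$ to each arc of radius $1/MP$. Since $p1_{p|n}-1=\sum_{a\not\equiv0}e(an/p)$, summing geometric series gives
\begin{equation}\label{geom}
\E\Big|\sum_{n\in J}(p1_{p|n}-1)e((\gamma-\theta)n)\Big|\ll MP\,\Delta_P(\gamma)\log P
\end{equation}
for any $\theta$ and any interval $J$ of at most $MP$ integers. Here $J$ may be random.

\begin{lemma}[Good roots]\label{roots}
Let $(p,\omega)$ be a random pair.
\begin{enumerate}
\item There is a function $\gamma$ of $(p,\omega)$ with $p\gamma=\omega$ and $\Delta_P(\gamma)\leq\delta_0$.
\item There is a function $\gamma$ of $(p,\omega)$ with $p\gamma=\omega$ and $\E_b\,\Delta_P(b\gamma)\leq\delta_0$.
\item We have $\Delta_P(0)\leq\delta_0$.
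\end{enumerate}
\end{lemma}

\begin{proof}
We treat (i) together with (ii), reading $B=b=1$ for (i). Let $T\geq3/\delta_0$ be a moderate quantity to be specified. As long as there is a $\Xi\in\T$ such that $\|\omega-p\Xi\|\leq T/BM$ on an event of probability at least $1/T$ on which $\gamma$ is still undefined, define $\gamma$ on this event to be a root with $\|\gamma-\Xi\|\leq T/BMP$. This happens at most $T$ times. On the remaining event $\mathcal R$ take any root.

Consider one of the chosen events, and any $b$ and $\theta$. We claim that the part of this event on which $\|\theta-b\gamma-a/p\|\leq1/MP$ for some $a\not\equiv0$ has probability at most $\delta_0/3T$. On this part $\|\theta-b\Xi-a/p\|\leq3T/MP$, so $\|p(\theta-b\Xi)\|\leq6T/M$. If the claim failed, Lemma \ref{vino}(ii) would give $\|\theta-b\Xi\|\leq6T/MP$. Then $\|a/p\|\leq9T/MP<1/p$, which is absurd. The same argument with $\Xi=0$ proves (iii).

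It remains to show that, for all but a proportion $\delta_0/3$ of the $b$,
\begin{equation}\label{rem}
\sup_\theta\P\big(\mathcal R\text{ and }\|b\omega-p\theta\|\leq2/M\big)\leq\delta_0/3.
\end{equation}
In case (i) this holds because the process stopped. In case (ii) suppose that it fails, with witnesses $\theta_b$. Let $\mathcal N$ be the random set of $b$ with $\|b\omega-p\theta_b\|\leq2/M$, and put $\rho:=\delta_0^2/20$. With probability at least $\rho$, the event $\mathcal R$ occurs and $|\mathcal N|\geq\rho B$.

Let $Z_0:=100/\rho^2$ and $Z_i:=\min(Z_0M^{i/2},B)$, and let $t\leq5A^7$ be the first index with $Z_t=B$. Suppose $|\mathcal N|\geq\rho B$. Cut $[B,2B]$ into intervals of length $Z_i$ and apply Cauchy--Schwarz. This shows that, among the pairs with $0<b-b'\leq Z_i$, a proportion at least $\rho^2/16$ lie in $\mathcal N^2$ and satisfy $b-b'\geq\rho^2Z_i/20$. Choose a pair at random for each $i$, independently, and take differences. We obtain integers $D_i\in[\rho^2Z_i/20,Z_i]$, frequencies $\vartheta_i$, and an event $\mathcal R'\subset\mathcal R$ of probability at least $\rho(\rho^2/16)^{t+1}$ on which
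\[ \|D_i\omega-p\vartheta_i\|\leq4/M\qquad(0\leq i\leq t). \]
The reciprocal of this probability is moderate.

We claim that for each $i$ there is a $\Xi_i$ such that $\|D_0\omega-p\Xi_i\|\leq4D_0/MD_i$ on $\mathcal R'$. Take $\Xi_0=\vartheta_0$. Given $\Xi_i$, let $\beta$ be the real number of least modulus representing $D_0\omega-p\Xi_i$, and put $\vartheta:=D_0\vartheta_{i+1}-D_{i+1}\Xi_i$. On $\mathcal R'$ we have
\[ \|D_{i+1}\beta-p\vartheta\|\leq4D_0/M,\qquad|D_{i+1}\beta|\leq\tfrac12M^{-1/3}. \]
By Lemma \ref{vino}(ii), $\vartheta$ has a real representative with $|\vartheta|\leq M^{-1/3}/P$. With this representative $|D_{i+1}\beta-p\vartheta|\leq4D_0/M$ as real numbers, so we may take $\Xi_{i+1}=\Xi_i+\vartheta/D_{i+1}$.

Finally, $p$ is invertible modulo $D_0$. So on $\mathcal R'$ the point $\omega$ is within $4/MD_t\leq80/\rho^2BM$ of $p(\Xi_t+a)/D_0$ for some $a\bmod D_0$. Pigeonholing in $a$ contradicts the termination of the process, if $T$ is a large enough moderate quantity. This proves \eqref{rem}.
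\end{proof}

\begin{proof}[Proof of Lemma \ref{base}]
For each integer $w\geq0$, pick $p\sim P$ at random, and then pick $x$ at random subject to $wHP\leq px<(w+1)HP$. Define $\alpha_p(x)$ on this range by applying Lemma \ref{roots}(i) to $(p,\alpha(x))$. We have
\[ R_P[U](n)=\E_{p\sim P}\frac1H\int U(p,x)1_{(px,px+pH]}(n)(p1_{p|n}-1)e(\alpha_p(x)n)\,dx. \]
At most four values of $w$ contribute on $J$, so the claim follows from \eqref{geom}.
\end{proof}

\section{Lists of frequencies}\label{list-sec}

A \emph{path of length $j$} is a tuple $(q_1,\dots,q_j,q'_1,\dots,q'_j)\in\QQ^{2j}$. Its \emph{vertices} are the integers
\[ b_i:=q_1\cdots q_i\,q'_{i+1}\cdots q'_j\qquad(0\leq i\leq j). \]
Given a real $k>0$, the path is \emph{good below $k$} if
\[ \|q_i\alpha(k/b_{i-1})-q_i'\alpha(k/b_i)\|\leq Q/H\qquad(1\leq i\leq j). \]
We say that $\theta\in\T$ \emph{covers $b$ below $k$ to within $E$} if $\|\alpha(k/b)-b\theta\|\leq E/H$. Put $L:=\lceil122/\eta\rceil$. The function $\alpha$ may be arbitrary in this section.

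\begin{proposition}[Lists]\label{lists}
For each $k>0$ there is a set $\LL(k)\subset\T$ of size at most $L$ with the following property. The proportion of paths of length $\ell$ which are good below $k$, but for which no element of $\LL(k)$ covers $b_0$ to within $15^\ell$, is $O(2^\ell\eta)$.
\end{proposition}

We begin with some elementary facts.

\begin{lemma}\label{crt}
Let $0\leq\zeta\leq Q^{-2}$, and let $q,q'\in\QQ$ be distinct.
\begin{enumerate}
\item If $\|q\theta\|,\|q'\theta\|\leq\zeta$ then $\|\theta\|\leq\zeta/Q$.
\item If $\|b_i\theta\|\leq\zeta$ for all vertices of a path of length $j$ with distinct primes, then $\|\theta\|\leq\zeta/Q^j$.
\item If $\|\theta\|>\zeta/Q^j$, then $\|q_1\cdots q_j\theta\|\leq\zeta$ for a proportion at most $j/|\QQ|$ of the tuples in $\QQ^j$.
\item If $\|q'\theta_1-q\theta_2\|\leq\zeta$, there is a $\theta$ with $q\theta=\theta_1$ and $\|q'\theta-\theta_2\|\leq\zeta/Q$.
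\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $\theta$ is within $\zeta/Q$ of fractions $a/q$ and $a'/q'$. These differ by less than $1/qq'$, so both are integers. For (ii), induction on $j$ shows that $\|q_j'\theta\|$ and $\|q_1\theta\|$ are at most $\zeta/Q^{j-1}$, and we apply (i). For (iii), by (i) all but at most one $q_1$ satisfy $\|q_1\theta\|>\zeta/Q^{j-1}$, and we induct. For (iv), as $\theta$ runs over the $q$th roots of $\theta_1$, the point $q'\theta$ runs over all the $q$th roots of $q'\theta_1$. One of these is within $\zeta/q$ of $\theta_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lists}]
We construct sets $\LL_j(k)$ of size at most $L$ by induction on $j\leq\ell$, for all $k$ at once. They will have the property that, apart from a proportion $\eta_j$ of all paths of length $j$, each path that is good below $k$ has all its vertices covered to within $E_j:=15^j$ by a single element of $\LL_j(k)$. We take $\LL_0(k)=\{\alpha(k)\}$ and $\eta_0=0$, and we shall obtain $\eta_{j+1}\leq2\eta_j+124\eta$. Then $\LL=\LL_\ell$ is as required.

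\emph{Matching.} Consider a good path of length $j+1$, and write $q=q'_{j+1}$, $q'=q_1$. Its first $j$ steps form a good path below $k/q$, and its last $j$ steps form a good path below $k/q'$. Discarding a proportion $2\eta_j+\eta$ of the paths, we may assume that all the primes are distinct and that these two subpaths are covered by $\theta_1\in\LL_j(k/q)$ and $\theta_2\in\LL_j(k/q')$. Then
\begin{equation}\label{match}
\|q'\theta_1-q\theta_2\|\leq\zeta:=2E_jQ^{1-j}/H.
\end{equation}
For $j=0$ this follows from the definition of a good path. For $j\geq1$ it follows from Lemma \ref{crt}(ii), applied to the path with vertices $b_1/qq',\dots,b_j/qq'$.

Form the bipartite graph with vertices $(q,\theta)$, $\theta\in\LL_j(k/q)$, on each side, joining $(q,\theta_1)$ to $(q',\theta_2)$ when $q\neq q'$ and \eqref{match} holds. Attach to each edge $e$ the frequency $\theta_e$ given by Lemma \ref{crt}(iv). If our path gives the edge $e$, then $\theta_e$ covers all its vertices to within $5E_j$.

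\emph{Clustering.} Put $\sigma:=E_j/HQ^{j+1}$. Take a $4$-cycle in the graph whose four primes are distinct. For two of its edges meeting at a vertex with prime $q$, the difference of their frequencies is a fraction $a/q$, exactly if the vertex is on the left and up to an error $2\zeta/Q^2=4\sigma$ if it is on the right. The four differences sum to zero, and $8\sigma<(2Q)^{-4}$, so all four fractions vanish. Hence opposite edges have frequencies within $4\sigma$ of each other.

By Cauchy--Schwarz, any set of at least $\eta|\QQ|^2$ edges contains at least $(\eta/L^2)^4(L|\QQ|)^4$ labelled $4$-cycles, of which at most $6L^4|\QQ|^3$ repeat a prime. So one of its edges is opposite to at least $\frac12(\eta/L^2)^4(L|\QQ|)^2$ others in $4$-cycles with distinct primes. Select its frequency, delete those others, and repeat. We obtain a moderate number of frequencies such that all but $\eta|\QQ|^2$ edges have $\theta_e$ within $4\sigma$ of one of them. Let $\mathcal M$ be a maximal $\sigma$-separated subset of these frequencies. After discarding a further proportion $\eta$ of the paths, each remaining path is covered by an element of $\mathcal M$ to within $5E_j+2Q^{j+1}\cdot5\sigma H=E_{j+1}$.

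\emph{Pruning.} The set $\mathcal M$ is too large to continue the induction with. For $\theta\in\mathcal M$ let $\rho(\theta)$ be the proportion of tuples in $\QQ^{j+1}$ whose product is covered by $\theta$ to within $E_{j+1}$. Split $\mathcal M$ into $61$ classes, in each of which the elements are more than $30\sigma$ apart. By Lemma \ref{crt}(iii), two elements of one class both cover a proportion at most $\ell/|\QQ|$ of the tuples. As $|\mathcal M|^2\ell\leq|\QQ|$, it follows that $\sum_\theta\rho(\theta)\leq122$.

Let $\LL_{j+1}(k):=\{\theta\in\mathcal M:\rho(\theta)\geq\eta\}$, which has at most $L$ elements. The two end vertices of a random path are independent. So the proportion of paths covered by an omitted element is at most $\sum_{\rho(\theta)<\eta}\rho(\theta)^2\leq122\eta$. This closes the induction.
\end{proof}

\section{An expansion estimate}\label{expand-sec}

Fix scales $P'<P$, and put $N:=MP$, $N':=MP'$. For a real $\kappa$ and an integer $b\in[B,2B]$ let $n_0:=\lfloor\kappa/b\rfloor$, and define the intervals of integers
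\[ I_j:=\{n_0+y:\ jN'B/b<y\leq(j+1)N'B/b\}\quad(0\leq j<P/P'),\qquad I:=\bigcup_jI_j. \]
Thus $|I_j|\leq N'$ and $|I|\leq N$. Let $\nu_p(n)$ be one of the three weights $p1_{p|n}$, $p1_{p|n}-1$ and $1$, the same one for all $p\sim P$. Let $\nu'_{p'}$, for $p'\sim P'$, be another such choice. Given frequencies $\gamma_p,\gamma_{p',j}\in\T$, put
\[ \chi_p(n):=\nu_p(n)e(b\gamma_pn),\qquad\chi_{p',j}(n):=\nu'_{p'}(n)e(b\gamma_{p',j}n), \]
and
\[ \Lambda(\kappa,b):=\sup_{|u_p|,|v_{p',j}|\leq1}\Big|\frac1N\sum_j\sum_{n\in I_j}\big(\E_{p}\,u_p\chi_p(n)\big)\overline{\big(\E_{p'}\,v_{p',j}\chi_{p',j}(n)\big)}\Big|. \]

\begin{proposition}[Expansion]\label{expand}
Let $\kappa$ be uniformly distributed in $[Y,2Y]$, where $Y\geq B^5$. Let the $\gamma_p,\gamma_{p',j}$ be arbitrary measurable functions of $\kappa$, not depending on $b$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\nu'_{p'}=p'1_{p'|n}-1$, and $\E_b\,\Delta_{P'}(b\gamma_{p',j})\leq\delta_0$ for all $\kappa$ and $j$.
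\item[(b)] $\nu_p=p1_{p|n}-1$, and $\gamma_p=0$ for all $p$.
\end{enumerate}
Then $\E_\kappa\E_b\,\Lambda(\kappa,b)\leq\delta$.
\end{proposition}

\begin{proof}
Define positive semidefinite matrices indexed by $I$ by
\[ K(n,n'):=\frac1N\E_p\,\chi_p(n)\overline{\chi_p(n')},\qquad K'(n,n'):=\frac1{N'}\sum_j1_{n,n'\in I_j}\E_{p'}\,\chi_{p',j}(n)\overline{\chi_{p',j}(n')}. \]
Then $K=\mathcal X\mathcal X^*$ and $K'=\mathcal X'\mathcal X'^*$, where $\mathcal Xu=N^{-1/2}\E_pu_p\chi_p$ and $\mathcal X'v=N'^{-1/2}\sum_j1_{I_j}\E_{p'}v_{p',j}\chi_{p',j}$. We use averages over the primes and sums over $j$ and $n$ in the norms, so $\|u\|\leq1$ and $\|v\|\leq(N/N')^{1/2}$. Hence $\Lambda\leq\|\mathcal X^*\mathcal X'\|$, and
\[ \Lambda^{2m}\leq\tr(KK')^m. \]
The trace is a sum over closed walks $n_0+y_1,\dots,n_0+y_{2m}$, averaged over a prime $p_i$ for each step. The steps are alternately \emph{long} ($p_i\sim P$) and \emph{short} ($p_i\sim P'$). The phases depend only on the differences of the $y_i$.

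\smallskip\emph{Step 1: decoupling.} Fix the $y_i\in[1,N]$ and the $p_i$. The range of $b$ splits into $O(mP)$ intervals, on each of which it is determined which of the $I_j$, if any, contains each $n_0+y_i$. On such an interval the summand has the form $e(b\xi)G(n_0)$. Here $\xi$ depends on $\kappa$ but not on $b$, while $G$ is a fixed function, bounded by $P^{O(m)}$, with period $D\leq(2P)^{2m}\leq B$. By Lemma \ref{decouple} we may replace $G(n_0)$ by the mean of $G$. The total error in the expectation of the trace is $P^{O(m)}B^{-1/5}\leq1/M$, since $P^{O(m)}=H^{O(A^5)}$.

It therefore suffices to fix $\kappa$ and $b$, index the matrices by $y$, and estimate the expected trace when $n_0$ is replaced by an integer uniformly distributed modulo the product of all the large primes. Let $\overline K,\overline K'$ be the expectations of $K,K'$ in this model.

\smallskip\emph{Step 2: repeated primes.} We claim that
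\begin{equation}\label{repeat}
\E_{n_0}\tr(KK')^m=\tr(\overline K\,\overline K')^m+O\big((\log H)^{O(m)}/M\big).
\end{equation}
Expand the weights, so that each end $n$ of the $i$th step carries either $p_i1_{p_i|n}$ or $\pm1$. Let $d_i$ be the displacement of the step. If both ends carry the first factor, rewrite their product as $p_i1_{p_i|n}\cdot p_i1_{p_i|d_i}$, with $n$ the start of the step. Each step then has at most one factor $p_i1_{p_i|n}$, and we call that end its \emph{anchor}. Let $W$ be the expectation over $n_0$ of the product of these factors. In $\tr(\overline K\,\overline K')^m$ the same expansion holds with $W$ replaced by $1$. So the difference in \eqref{repeat} is bounded by $e^{O(m)}$ expressions of the form
\begin{equation}\label{walks}
e^{O(m)}N\,\E\,1_{d_1+\dots+d_{2m}=0}\,|W-1|.
\end{equation}
Here the pairs $(p_i,d_i)$ are independent. Each $d_i$ is either $p_ih_i$, with $h_i$ uniform in $[-M,M]$, or is uniform in $[-N,N]$ (for a long step) or $[-N',N']$ (for a short step).

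Call an anchored step $j$ a \emph{repeat} if an earlier anchored step has the same prime, and let $i(j)$ be the last such step. Then $i(j)\equiv j\pmod2$, and
\[ W=\prod_{j\text{ a repeat}}p_j\,1[\text{the anchors of }i(j)\text{ and }j\text{ are congruent mod }p_j]. \]
So $|W-1|\leq W+1$, and $W-1$ vanishes if there are no repeats. Two given primes coincide with probability $O(\log P/P')$, and Lemma \ref{mixing} applies to the other long steps. Thus the term $1$ contributes $(\log H)^{O(m)}/P'$ to \eqref{walks}.

For the term $W$, fix the number $r\geq1$ of repeats and the pairs $(i(j),j)$, in at most $(2m)^{2r}$ ways. Conditioning on the equalities $p_j=p_{i(j)}$ and removing the factors $p_j$ costs $O(\log P)^r$. The last displacement occurring in the congruence for $j$ is either $d_{j-1}$, whose prime differs from $p_j$, or $d_j$, in which case $d_j$ is uniform on an interval. Given all the primes and the earlier displacements, the congruence therefore has probability at most $1/M$. A displacement is the last one for at most two repeats, so all the congruences hold with probability at most $M^{-r/2}$. If $r\geq m/10$, the contribution to \eqref{walks} is at most $e^{O(m)}NM^{-r/3}\leq1/M$.

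If $r<m/10$, keep only one congruence, modulo $p$ say. Its two anchors divide the closed walk into two arcs, and the displacements along each arc sum to $0\bmod p$. One arc contains at least $m/2$ long steps, and at least $m/4$ of these are not involved in any of the equalities between primes. By Lemma \ref{mixing}, given everything else, they close up the walk with probability at most $(\log H)^{O(m)}/N$. The other arc contains a step whose prime is not $p$, so its congruence has probability at most $1/M$. The contribution is $(\log H)^{O(m)}/M$, which proves \eqref{repeat}.

\smallskip\emph{Step 3: the averaged matrices.} We have
\[ \overline K(y,y')=\frac1N\E_p\sum_ae\big((b\gamma_p+a/p)(y-y')\big), \]
where $a$ runs over all residues mod $p$, the non-zero residues, or $0$ alone, according to the choice of $\nu_p$. A similar formula holds for each block $\overline K'_j$ of the block diagonal matrix $\overline K'$. By \eqref{sieve} all these matrices have norm $O(1)$. In case (a) we have moreover $\|\overline K'_j\|\ll\Delta_{P'}(b\gamma_{p',j})$, and in case (b) we have $\|\overline K\|\ll\Delta_P(0)\leq\delta_0$. Since $|\overline K(y,y')|\leq\frac1N\E_p(p1_{p|y-y'}+1)$, Lemma \ref{mixing} shows that the diagonal entries of $\overline K^{m-1}$ and $\overline K^m$ are at most $(\log H)^{O(m)}/N$.

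The Lieb--Thirring inequality \cite{lt} states that $\tr(\overline K\,\overline K')^m\leq\tr(\overline K^m\overline K'^m)$ for positive semidefinite matrices. In case (a) the right side is at most
\[ \sum_j\|\overline K_j'\|^m\sum_{n_0+y\in I_j}\overline K^m(y,y)\leq(\log H)^{O(m)}\,\E_j\,\Delta_{P'}(b\gamma_{p',j}). \]
In case (b) it is at most $e^{O(m)}\|\overline K\|\tr\overline K^{m-1}\leq(\log H)^{O(m)}\delta_0$. In both cases
\[ \E_\kappa\E_b\,\Lambda^{2m}\leq(\log H)^{O(m)}(\delta_0+1/M)\leq\delta^{2m}.\qedhere \]
\end{proof}

\section{Applying the expansion estimate}\label{apply-sec}

For an integer $b\in[B,2B]$ let
\[ \mathcal G_b:=\{x>0:\ \|\alpha(x)-b\theta\|\leq15^\ell/H\text{ for some }\theta\in\LL(bx)\}. \]
Let $\Psi^0_P,\Phi^0_P$ be defined like $\Psi_P,\Phi_P$, but with all the $\alpha(x)$ and $\alpha_p(x)$ replaced by $0$.

\begin{proposition}\label{apply}
Let $P'<P$ be scales.
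\begin{enumerate}
\item We have
\[ \E_b\sup_{U,V}\big|\langle\Psi_P[U],R_{P'}[V]\rangle\big|\leq\delta^{1/2}, \]
where the supremum is over $1$-bounded $U,V$ that vanish unless $x\in\mathcal G_b$.
\item For all $1$-bounded $U,V$, both $\langle\Psi^0_P[U],\Psi^0_{P'}[V]\rangle$ and $\langle\Psi^0_P[U],\Phi^0_{P'}[V]\rangle$ are within $\delta^{1/2}$ of $\langle\Phi^0_P[U],\Phi^0_{P'}[V]\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Localisation.} Give $\kappa$ the probability density proportional to $1/\kappa$ on $[BX_0,2^sBX_0]$, where $s$ is least with $2^sX_0\geq2X$. On each dyadic interval this is comparable to the uniform distribution, so Proposition \ref{expand} applies up to a constant factor. For fixed $b$ and $n\geq X_0/2$ we have
\[ \int\frac{1_{n\in I}}N\frac{d\kappa}\kappa=\frac B{bn}\Big(1+O\Big(\frac1N+\frac N{X_0}\Big)\Big). \]
The intervals $I$ containing $X_0$ or $X$ are negligible, because $\Omega_P(n)\ll\log P\log n$. So if $|F|\leq\Omega_P$ and $|F'|\leq\Omega_{P'}$, then for every $b$
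\begin{equation}\label{local}
|\langle F,F'\rangle|\ll\E_\kappa\Big|\frac1N\sum_{n\in I}F(n)\overline{F'(n)}\Big|+\frac1M.
\end{equation}
In the same way $\E_\kappa\frac1N\sum_{n\in I}\Omega_P(n)^2\ll\log P$, and likewise for $P'$.

\smallskip\emph{Proof of} (ii). For $n\in I$, the integral defining $\Psi^0_P[U]$ or $\Phi^0_P[U]$ is within $O(M/H)$ of a constant $u_p$. The same is true on each $I_j$ for the scale $P'$. Now use \eqref{local}. Case (a) of Proposition \ref{expand}, with all frequencies zero, together with Lemma \ref{roots}(iii), bounds $\langle\Psi^0_P[U],\Psi^0_{P'}[V]-\Phi^0_{P'}[V]\rangle$ by $O(\delta)$. Case (b) does the same for $\langle\Psi^0_P[U]-\Phi^0_P[U],\Phi^0_{P'}[V]\rangle$.

\smallskip\emph{Proof of} (i). Enumerate $\LL(k)$ as $\theta_1(k),\dots,\theta_L(k)$, padding the list arbitrarily if necessary. For $n\in I$, replace the range of integration in $\Psi_P[U](n)$ by $[\kappa/bp-H,\kappa/bp]$, at a cost of $O(M/H)\Omega_P(n)$. Write
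\[ bx=\kappa/p-t,\qquad0\leq t\leq bH\leq2BH. \]
If $x\in\mathcal G_b$ then $\alpha(x)$ is within $15^\ell/H$ of $b\theta_i(\kappa/p-t)$ for some $i$, and we take the least such $i$. As $n/p$ varies by at most $M$, we may replace $\alpha(x)$ by this frequency, at the cost of a constant phase and an error $O(15^\ell M/H)$. Hence on $I$
\begin{equation}\label{rep}
\Psi_P[U](n)=\frac{2B}b\,\E_{t\in[0,2BH]}\sum_{i\leq L}\E_p\,u_p\,p1_{p|n}\,e(b\gamma_pn)+O(H^{-1/3})\Omega_P(n).
\end{equation}
Here $\gamma_p$ is any root with $p\gamma_p=\theta_i(\kappa/p-t)$. It depends on $\kappa,t,i$ but \emph{not on $b$}. The $1$-bounded coefficients $u_p$ depend on everything except $n$.

Do the same for $\Psi_{P'}[V]$ on each $I_j$, with $\kappa_j:=\kappa+jN'B$ in place of $\kappa$. This time choose the roots $\gamma_{p',j}$ of $\theta_{i'}(\kappa_j/p'-t')$ by Lemma \ref{roots}(ii), separately for each $\kappa,j,t',i'$. Let $G$ be the main term obtained, and let $\widetilde G$ be the same expression with the factors $p'1_{p'|n}$ deleted. Then on $I$
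\begin{equation}\label{split}
R_{P'}[V]=(G-\widetilde G)+\big(\widetilde G-\Phi_{P'}[V]\big)+O(H^{-1/3})\Omega_{P'}.
\end{equation}
Insert \eqref{split} into \eqref{local} and average over $b$. All the bounds that follow are uniform in $U,V$ before the average is taken. The error term contributes $O(H^{-1/4})$. By \eqref{rep} and case (a) of Proposition \ref{expand}, applied for each $t,t',i,i'$, the term $G-\widetilde G$ contributes $O(L^2\delta)$.

It remains to treat $F:=\widetilde G-\Phi_{P'}[V]$, which compares two different systems of roots. On $I_j$ this is a superposition, with total mass $O(L)$, of functions $1_J(n)e(\theta n)$ with $J\subset I_j$ an interval. Therefore
\[ \frac1{N'}\sum_{n\in I_j}|F(n)|^2\ll L\sup_{J,\theta}\Big|\frac1{N'}\sum_{n\in J}F(n)e(-\theta n)\Big|. \]
Substitute for $F$ from \eqref{split}. We bound the Fourier coefficients of $R_{P'}[V]$ by Lemma \ref{base}, and those of $G-\widetilde G$ by \eqref{geom} and the choice of the $\gamma_{p',j}$. This gives
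\[ \E_\kappa\E_b\sup_V\frac1N\sum_{n\in I}|F(n)|^2\ll L^2\delta_0\log P. \]
By Cauchy--Schwarz, $F$ contributes $O(L\delta_0^{1/2}\log P)$. The sum of the three contributions is at most $\delta^{1/2}$.
\end{proof}

\section{The common walk}\label{walk-sec}

We now choose $Q$ and prove Theorem \ref{orth}. The first lemma is the descent argument of \cite{mrt}. For $y>0$ let
\[ \mathcal A(y):=\Big\{\beta\in\T:\ \Big|\frac QH\sum_{y<n\leq y+H/Q}f(n)e(-\beta n)\Big|\geq\eps/2\Big\}. \]
By the large sieve, $\mathcal A(y)$ is covered by $O(\eps^{-2})$ arcs of length $Q/H$. We fix such arcs.

\begin{lemma}[Descent]\label{descent}
We can choose $Q\in[H^{1/A^2},H^{1/A}]$ so that
\[ \frac1{\log X}\int_1^{X^2}1_{x\text{ rich}}\,\P_{q\in\QQ}\big(q\alpha(x)\notin\mathcal A(x/q)\big)\frac{dx}x\ll\eps. \]
\end{lemma}

\begin{proof}
Let $x$ be rich, and put $a_n=f(n)e(-\alpha(x)n)1_{(x,x+H]}(n)$. Applying the large sieve to the fractions $a/q$ gives the Tur\'an--Kubilius--Elliott inequality
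\[ \sum_{q\leq\sqrt H}\frac1q\Big|\frac qH\sum_{q|n}a_n-\frac1H\sum_na_n\Big|^2\ll1. \]
For $q\in\QQ$, multiplicativity shows that $|\frac qH\sum_{q|n}a_n|$ is within $O(1/\ell')$ of the quantity in the definition of $\mathcal A(x/q)$, evaluated at $\beta=q\alpha(x)$. Divide $[H^{1/A^2},H^{1/A}]$ into consecutive intervals $[Q,(1+\frac1{2\ell'})Q)$. The sum of $1/q$ over all their primes is $\gg\log A$, while for each rich $x$ the sum over those with $q\alpha(x)\notin\mathcal A(x/q)$ is $O(\eps^{-2})$. Since $\eps^{-2}/\log A=\eps$, the claim follows by averaging over $x$ and pigeonholing.
\end{proof}

Say that a rich $x$ \emph{approves} the proposal $(q,q')\in\QQ^2$ if $xq'/q$ is rich and
\[ \|q\alpha(x)-q'\alpha(xq'/q)\|\leq Q/H. \]
Consider the following walk on pairs $z=(x,x')$ of rich points. We draw $\ell'$ independent uniform proposals. At each turn, if $x$ and $x'$ both approve the proposal $(q,q')$, it is \emph{accepted} and we move to $zq'/q$. Otherwise we stay at $z$. The walk is \emph{stuck} if fewer than $\ell$ proposals are accepted.

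\begin{lemma}[The walk moves]\label{moves}
Let $p>p'$ be large primes. For $C\geq1$ put
\[ \Sigma_C:=\{(x,x'):\ H^{A^7}/C\leq x\leq CX,\ |px-p'x'|\leq CHp\},\qquad d\nu:=\frac{p'}{Hp\log X}\frac{dx\,dx'}x. \]
Then the integral of $\P(\text{the walk from }z\text{ is stuck})$ over the rich pairs $z\in\Sigma_1$, with respect to $\nu$, is $O(\eps)$.
\end{lemma}

\begin{proof}
On $\Sigma_4$ the measure $\nu$ has mass $O(1)$, and both of its marginals are $O(dx/x\log X)$ and supported in $[1,X^2]$. Call a rich pair \emph{slow} if a proposal made there is accepted with probability less than $\eps^5/2$. We first show that the slow pairs in $\Sigma_2$ have measure $O(\eps)$.

Let $z=(x,x')$ be a rich pair and $q\in\QQ$. If $q\alpha(x)\in\mathcal A(x/q)$ and $q\alpha(x')\in\mathcal A(x'/q)$, colour $(z,q)$ by a pair of arcs containing these two frequencies. There are $O(\eps^{-4})$ colours for each value of $z/q$. By Lemma \ref{descent} the uncoloured $(z,q)$ with $z\in\Sigma_2$ have measure $O(\eps)$.

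If $(z,q)$ and $(zq'/q,q')$ have the same colour, then $(q,q')$ is accepted at $z$. Call a coloured $(z,q)$ \emph{rare} if its colour is shared in this way for a proportion less than $\eps^5$ of the $q'$. For each point $w$, the proportion of $q$ for which $(wq,q)$ is rare is $O(\eps^{-4}\eps^5)$. The substitution $w=z/q$ then shows that the rare $(z,q)$ have measure $O(\eps)$, since dilation by $q/Q$ maps $\Sigma_2$ into $\Sigma_4$ in either direction and changes $\nu$ by a factor at most $2$. If $z$ is slow, then $(z,q)$ is uncoloured or rare for at least half of the $q$. This proves the claim.

Now $(q,q')$ is accepted at $z$ if and only if $(q',q)$ is accepted at $zq'/q$. So the walk preserves the dilation-invariant measure $dx\,dx'/x^2$ on rich pairs. During the walk the total dilation lies between $1/2$ and $2$. Hence, at each fixed time, the walks started in $\Sigma_1$ which are at a slow pair have measure $O(\eps)$. By Markov's inequality, so do the walks which spend at least $\ell'/2$ turns at slow pairs.

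On the other hand, the expected number of turns spent at pairs that are not slow, before the $\ell$th acceptance, is at most $2\ell\eps^{-5}$. This number reaches $\ell'/2$ with probability at most $4\eps^{-5}/A\ll\eps$. A stuck walk is of one of these two kinds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orth}]
On each interval of length $MP'$, the function $\Phi_P[U_0]$ is a superposition, with mass $O(1)$, of linear phases restricted to subintervals. So Lemma \ref{base} gives $\langle\Phi_P[U_0],R_{P'}[U_0]\rangle\ll\delta_0\log P$. It remains to bound $\langle\Psi_P[U_0],R_{P'}[U_0]\rangle$.

Draw the $\ell'$ proposals. A \emph{transcript} $\tau$ is one of the $4^{\ell'}$ possible records of whether each of the two coordinates approved at each turn. It determines which proposals are accepted, and hence the dilation at each turn. Let $U_\tau(x)$ be the indicator that $x$ is rich and that, when $x$ is moved by these dilations, its verdicts are those which $\tau$ records for the first coordinate. Define $V_\tau(x')$ in the same way for the second coordinate. Then $U_\tau(x)V_\tau(x')$ is the indicator that $(x,x')$ is a rich pair whose walk has transcript $\tau$. Consequently, for every choice of the proposals,
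\begin{equation}\label{trans}
\langle\Psi_P[U_0],R_{P'}[U_0]\rangle=\sum_\tau\langle\Psi_P[U_0U_\tau],R_{P'}[U_0V_\tau]\rangle.
\end{equation}
We bound the expectation of the right side over the proposals.

\emph{Stuck transcripts.} The term for $\tau$ is at most $\langle\Psi^0_P[U_\tau],\Psi^0_{P'}[V_\tau]+\Phi^0_{P'}[V_\tau]\rangle$ in magnitude. By Proposition \ref{apply}(ii), the stuck transcripts contribute at most
\[ 2\sum_{\tau\text{ stuck}}\langle\Phi^0_P[U_\tau],\Phi^0_{P'}[V_\tau]\rangle+O(4^{\ell'}\delta^{1/2}). \]
Expand the inner product. For given $p,p',x,x'$, at most $Hp'$ integers $n$ occur. They satisfy $n\asymp px$, and they occur only if $(x,x')\in\Sigma_1$. So the expectation of the sum is bounded by a constant times the average over $p,p'$ of the integral in Lemma \ref{moves}. It is therefore $O(\eps)$.

\emph{Other transcripts.} Fix a transcript $\tau$ with at least $\ell$ acceptances. As $\tau$ is fixed, the proposals $(q_i,q_i')$ at its first $\ell$ accepting turns form a uniformly random path. Put $b:=q_1'\cdots q'_\ell\in[B,2B]$. If $U_\tau(x)=1$ or $V_\tau(x)=1$, then this path is good below $bx$. By Proposition \ref{lists}, integrated over $k=bx$, the set of such $x\in[1,X]$ that are not in $\mathcal G_b$ has expected measure $O(2^\ell\eta)$ with respect to $dx/x\log X$. Removing this set from the supports changes $\Psi_P[U_0U_\tau]$ and $R_{P'}[U_0V_\tau]$ by functions of expected $L^1$-norm $O(2^\ell\eta)$. By \eqref{omega} and the inequality $\|F\|_2\leq\|F\|_1^{1/3}\|F\|_4^{2/3}$, the expected change in the inner product is $O((2^\ell\eta)^{1/3}\log^2P)$.

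What is left is bounded by the supremum in Proposition \ref{apply}(i). Our $b$ takes any given value with probability at most $\ell!/|\QQ|^\ell\leq(\log H)^{4\ell}/B$. So the expected size of what is left is $O((\log H)^{4\ell}\delta^{1/2})$.

Summing over $\tau$, we find that \eqref{trans} is
\[ \ll\eps+4^{\ell'}\Big((2^\ell\eta)^{1/3}\log^2P+(\log H)^{4\ell}\delta^{1/2}\Big)\ll\eps. \]
This proves Theorem \ref{orth}, and with it Theorems \ref{propagate} and \ref{mainthm}.
\end{proof}

\appendix

\section{Three equidistribution lemmas}

\begin{lemma}[Vinogradov's lemma]\label{vino}\leavevmode
\begin{enumerate}
\item There is an absolute constant $C$ with the following property. Let $0<\rho<1/2$, $Z\geq\rho^{-C}$ and $0<\zeta\leq\rho^C$. If $\|n\theta\|\leq\zeta$ for at least $\rho Z$ integers $n\in[1,Z]$, then $\|d\theta\|\leq\rho^{-C}\zeta/Z$ for some integer $1\leq d\leq\rho^{-C}$.
\item Let $P$ be a scale, $T$ a moderate quantity and $0<\zeta\leq H^{-1/10}$. If $\|p\theta\|\leq\zeta$ for a proportion at least $1/T$ of the $p\sim P$, then $\|\theta\|\leq\zeta/P$.
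\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is standard, see \cite[Lemma 3.2]{gt-nil}. In (ii) it gives $\theta=a/d+\theta'$ with $(a,d)=1$, $d\leq T'$ and $|\theta'|\leq T'\zeta/P$, where $T'$ is moderate. For one of our primes we then have $\|pa/d\|\leq3T'\zeta<1/d$. So $d$ divides $p$, which forces $d=1$. Finally $|p\theta'|<1/2$, so $|p\theta'|=\|p\theta\|\leq\zeta$.
\end{proof}

\begin{lemma}[Mixing]\label{mixing}
Let $P$ be a scale, $N=MP$ and $m/4\leq r\leq m$. Let $d_1,\dots,d_r$ be independent. Suppose that each is either uniform on the integers in $[-N,N]$, or is a product $ph$ with $p\sim P$ and $h\in[-M,M]$ independent and uniform. Then $\P(d_1+\dots+d_r=t)\leq(\log H)^{O(m)}/N$ for every $t$.
\end{lemma}

\begin{proof}
This is trivial if some $d_i$ is of the first kind. Otherwise, replace the primes by all the integers in $(P,2P]$, at the cost of a factor $O(\log P)^r$. By Fourier inversion it suffices to show that $\int_\T g^r\ll1/N$, where
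\[ g(\theta):=\E_{P<n\leq2P}\min\big(1,1/M\|n\theta\|\big). \]
If $g(\theta)\geq\rho$, then $\|n\theta\|\leq2/\rho M$ for a proportion at least $\rho/2$ of the $n$. By Lemma \ref{vino}(i) there is an absolute $c>0$ such that, for $M^{-c}\leq\rho\leq1$, the set of such $\theta$ has measure $O(\rho^{-O(1)}/N)$. Summing over dyadic $\rho$ gives $\int g^r\ll1/N+M^{-cr}\ll1/N$, since $r\geq A^3/4$.
\end{proof}

\begin{lemma}[Decoupling]\label{decouple}
Let $\kappa$ be uniform in $[Y,2Y]$ with $Y\geq B^5$. For all integers $1\leq D\leq B$ and $r$,
\[ \E_\kappa\sup_{J,\xi}\Big|\frac1B\sum_{b\in J}\Big(1_{\lfloor\kappa/b\rfloor\equiv r\ (\mathrm{mod}\ D)}-\frac1D\Big)e(b\xi)\Big|\ll B^{-1/5}, \]
where the supremum is over intervals $J\subset[B,2B]$ and $\xi\in\T$.
\end{lemma}

\begin{proof}
The bracket equals $\psi(\kappa/bD)$, where $\psi$ is the indicator of an arc of $\T$ minus its mean. Replace $\psi$ by its Fej\'er mean of degree $\lfloor B\rfloor$, at an expected cost of $O(\log B/B)$. The $j$th Fourier coefficient is $O(1/|j|)$ and vanishes for $j=0$. Completing the sum over $J$ costs a factor $O(\log B)$. It therefore suffices to show, for $1\leq|j|\leq B$, that
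\[ \E_\kappa\sup_\xi|F(\xi)|\ll B^{3/4},\qquad\text{where }F(\xi):=\sum_{B\leq b\leq2B}e\Big(\frac{j\kappa}{bD}+b\xi\Big). \]
By Bernstein's inequality $\sup|F|^4\ll B\int_\T|F|^4$, and
\[ \E_\kappa\int_\T|F|^4=\sum_{b_1+b_2=b_3+b_4}\E_\kappa\,e\Big(\frac{j\kappa}D\cdot\frac{(b_1+b_2)(b_3b_4-b_1b_2)}{b_1b_2b_3b_4}\Big). \]
Unless $\{b_1,b_2\}=\{b_3,b_4\}$, the last fraction is $\gg B^{-3}$ in magnitude, and the expectation is $O(DB^3/Y)=O(1/B)$. So the sum is $O(B^2)$, as required.
\end{proof}

\section{Proof of Corollary \ref{sarnak}}\label{app-sarnak}

We may assume $|F|\leq1$. It suffices to work along a sequence of $X$ for which the measures $\frac1{\log X}\sum_{n\leq X}\frac1n\boldsymbol\delta_{T^ny}$ converge weakly, necessarily to an invariant probability measure $\nu$. Fix $\rho>0$. Let $O_{K,H}$ be the open set of $z\in Y$ for which there are $\alpha_1,\dots,\alpha_K\in\T$ and $|c_1|,\dots,|c_K|\leq K$ with
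\[ \E_{h\in[H]}\Big|F(T^hz)-\sum_{k\leq K}c_ke(\alpha_kh)\Big|<\rho. \]
In each ergodic component of $\nu$, the function $F$ is within $\rho/2$ in $L^1$ of a finite linear combination of unimodular eigenfunctions. By the ergodic theorem, $\nu$-almost every $z$ therefore lies in $\bigcap_{H\geq K}O_{K,H}$ for some $K$. So we can fix $K$ with $\nu(O_{K,H})>1-\rho$ for all $H\geq K$. As $O_{K,H}$ is open, the $n$ with $T^ny\in O_{K,H}$ have lower logarithmic density at least $1-\rho$ along our sequence. Averaging over shifts $h\in[H]$ gives
\[ \limsup\Big|\frac1{\log X}\sum_{n\leq X}\frac{\lambda(n)F(T^ny)}n\Big|\leq K^2\limsup_{X\to\infty}S_\lambda(H;X)+2\rho. \]
Let $H\to\infty$, apply Theorem \ref{mainthm}, and then let $\rho\to0$. \qed

\end{document}
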